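\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\h}{\mathbb H}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Almost every measured lamination is realizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

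\begin{abstract}
Let $\rho$ be a nonelementary representation of the fundamental group of a closed surface of genus at least two in $\SL(2,\C)$, not necessarily discrete or faithful. We prove that $\rho$ realizes all measured laminations in an open set of full Thurston measure. In particular, on every Heegaard surface of a closed hyperbolic three-manifold, the closure of the set of null-homotopic loops has measure zero. The corresponding statement for a handlebody was conjectured by Masur and proved by Kerckhoff.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$, with a fixed hyperbolic structure $Y$. Given a homomorphism $\rho\colon\pi_1(S)\to\PSL(2,\C)$, choose a smooth $\rho$-equivariant map $f\colon\h^2\to\h^3$. We say that $\rho$ \emph{realizes} a geodesic lamination on $Y$, with constant $c\ge1$, if
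$$d(f(x),f(y))\ \ge\ d(x,y)/c-c$$
whenever $x$ and $y$ lie on a common leaf of its lift to $\h^2$. Thus the leaves map to uniform quasigeodesics, which can be pulled tight as in Thurston's construction of pleated surfaces.

Let $\ML$ be the space of measured laminations. Let $\Omega_\rho\subset\ML\setminus\{0\}$ consist of the points having a neighborhood whose elements are all realized with one constant. This is an open cone, independent of $f$ and $Y$. Recall that $\rho$ is \emph{nonelementary} if it has no finite orbit in $\h^3\cup\partial\h^3$.

\begin{question}\label{q}
If $\rho$ is nonelementary, does $\Omega_\rho$ have full Thurston measure?
\end{question}

Realizability for nondiscrete representations was introduced by Bowditch \cite{Bo}, who treated the once-punctured torus and discussed the problem for general surfaces. On the punctured torus the exceptional laminations were studied further by Tan, Wong and Zhang \cite{TWZ} and, for real representations, by Ghazouani and Martin-Baillon \cite{GMB}. That setting is governed by the Farey tree, which is not available on a closed surface.

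\subsection{Discrete holonomy}
If $\rho$ is discrete and faithful, Question \ref{q} is answered by the theory of ending laminations of Thurston and Bonahon. The first unfaithful case is that of a Schottky group, where $S$ bounds a handlebody. Every limit of meridians then lies outside $\Omega_\rho$. Masur \cite{Ma86} conjectured that these limits form a null set, and Kerckhoff proved it (\cite{Ke}; see also Gadre's appendix to \cite{LM}).

For a Heegaard surface $S$ of a closed three-manifold, the analogous questions go back to Minsky (see \cite{Gor}). They concern the loops on $S$ that are null-homotopic in the manifold, and the group generated by the homeomorphisms of either handlebody that are homotopic to the identity in that handlebody. Ohshika and Sakuma \cite{OS} proved that this group has a nonempty domain of discontinuity in $\PML$, provided that the splitting has bounded combinatorics and high distance.

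\subsection{Realizability for arbitrary holonomy}
We answer Question \ref{q}.

\medskip
\noindent{\bf Theorem A.} (See Theorem \ref{main}.)
{\it Let $\rho\colon\pi_1(S)\to\PSL(2,\C)$ be nonelementary. If $g=2$, assume that $\rho$ lifts to $\SL(2,\C)$. Then $\ML\setminus\Omega_\rho$ has Thurston measure zero.}
\medskip

By \cite{GKM}, this applies to the holonomy of every complex projective structure on $S$.

\begin{remark}\rm
The assumption in genus two cannot be dropped. In this genus $\pi_1(S)$ is the even subgroup of $\langle r_0,\dots,r_5\mid r_i^2,\ r_0\cdots r_5\rangle$, where the $r_i$ are lifts of the hyperelliptic involution. Send $r_0$ to the identity, and $r_1,\dots,r_5$ to the half-turns about the vertices of a right-angled pentagon. The restriction $\rho$ is nonelementary; it is a pentagon representation of Le Fils \cite{LF}. We may choose $f$ with $f\circ r_0=f$.

The lift of a maximal measured lamination is $r_0$-invariant, and no ideal triangle is. So the fixed point of $r_0$ lies on a leaf, which $f$ folds in half. Hence $\Omega_\rho=\emptyset$. We make no claim about the other representations in genus two that do not lift.
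\end{remark}

\subsection{Simple loops and Heegaard splittings}
Write $\ell_\rho$ for translation length in $\h^3$.

\medskip
\noindent{\bf Theorem B.} (See \S\ref{s:app}.)
{\it Let $\rho$ be as in Theorem A.
\begin{itemize}
\item[(i)] The closure in $\PML$ of the set of simple loops with nonloxodromic image has measure zero.
\item[(ii)] For every $\epsilon>0$ there is $c>0$ such that, for all large $T$, a proportion at least $1-\epsilon$ of the simple loops with $\ell_Y\le T$ satisfy $\ell_\rho\ge c\,\ell_Y$.
\item[(iii)] The group of mapping classes fixing the conjugacy class of $\rho$ acts properly discontinuously on an open subset of $\PML$ of full measure.
\end{itemize}}
\medskip

The holonomy of an orientable hyperbolic three-manifold lifts to $\SL(2,\C)$. Therefore Theorem B gives the following.

\medskip
\noindent{\bf Corollary C.}
{\it Let $S$ be any Heegaard surface of a closed orientable hyperbolic three-manifold $N$. The closure in $\PML$ of the set of simple loops that are null-homotopic in $N$ has measure zero. The mapping classes preserving the homotopy class of $S\hookrightarrow N$ act properly discontinuously on an open set of full measure.}
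\medskip

No hypothesis on distance or combinatorics is needed. For a Schottky group, Theorem B (i) recovers Kerckhoff's theorem.

\subsection{Outline of the proofs}
The starting point is an idea of Baba \cite[\S4, \S7]{Ba}. A geodesic that makes small angles with the bending lamination of an equivariant pleated surface is mapped to a quasigeodesic, whatever the holonomy. Consequently one realized lamination controls everything carried by a thin traintrack around it. With \cite{GKM}, this shows $\Omega_\rho\neq\emptyset$ when $\rho$ lifts.

We apply this idea at every scale of $\ML$, in the manner of Kerckhoff. Magnifying $\ML$ along a Teichm\"uller ray replaces $\rho$ by a sequence of remarkings $\rho\psi$, which may diverge. In \S\ref{s:track} and \S\ref{s:tri} we construct traintracks that survive such degenerations. Finitely many of them serve all representations that are \emph{regular}, that is, not too close to elementary ones relative to their size. It follows that regular remarkings are rare along a typical ray aimed outside $\Omega_\rho$.

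The remaining danger is that the remarkings are attracted to the elementary representations. In \S\ref{s:energy} we use the superharmonicity of the reciprocal of the energy of harmonic maps. It keeps the remarkings away from the bounded representations, and it makes their size grow exponentially near the other elementary ones. In \S\ref{s:main} we show that exponential growth forces regularity at a positive proportion of times, which is a contradiction.

\section{Conventions and notation}

\begin{itemize}
\item We write $\pi=\pi_1(S)$, and $\Sigma$ is a standard set of $2g$ generators. A \emph{loop} on $S$ is an essential simple closed curve.
\item A \emph{representation} is a homomorphism $\pi\to\PSL(2,\C)$. From now on, if $g=2$, it is assumed to lift to $\SL(2,\C)$. Matrices are taken up to sign where this is harmless.
\item $\TT$ is Teichm\"uller space, $d$ is its Teichm\"uller metric, and $\Mod$ is the mapping class group. For an action $\sigma$ of $\pi$ and $\psi\in\Mod$, the precomposition $\sigma\psi$ is defined up to conjugacy. Thus $\Omega_{\sigma\psi}=\psi^{-1}\Omega_\sigma$.
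\item $\mu$ is the Thurston measure. It is $\Mod$-invariant and homogeneous under scaling.
\item $F\in\ML\setminus\{0\}$ is \emph{generic} if $i(F,F')=0$ only when $F'$ is a multiple of $F$. Almost every $F$ is generic \cite{Ma82,Ve}.
\item $C$ denotes a positive constant that may change from line to line.
\end{itemize}

\section{Preliminaries}

\subsection{The Teichm\"uller flow}(See \cite{GM,Ma82,Ve,ABEM}.)
The space $\QQ$ of nonzero quadratic differentials over $\TT$ is homeomorphic to the open set of filling pairs $(F,G)\in\ML\times\ML$, and $\Mod$ acts on it properly. Let $\QQ^1$ be the locus $i(F,G)=1$ of unit area. The Teichm\"uller flow is $g_t(F,G)=(e^tF,e^{-t}G)$. For $q=(F,G)\in\QQ^1$, let $X_t=X_t(q)\in\TT$ underlie $g_tq$, so that $\Ext_{X_t}(F)=e^{-2t}$. Extremal length satisfies
\begin{equation}\label{ext}
\Ext_{X'}\le e^{2d(X,X')}\Ext_X,\qquad i(F,F')^2\le\Ext_X(F)\Ext_X(F').
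\end{equation}

For $Z\subset\QQ^1$ put $Z^\sharp=\{(sF,sG):(F,G)\in Z,\ 1\le s\le2\}$ and $m(Z)=(\mu\times\mu)(Z^\sharp)$. This is the Masur--Veech measure. It has full support and is invariant under $\Mod$, under $g_t$, and under the rotations $q\mapsto e^{i\theta}q$. On $\QQ^1/\Mod$ it is finite, and $g_t$ is ergodic.

\subsection{Regular representations}
The \emph{size} of an isometric action $\sigma$ of $\pi$ on a metric space is
$$M(\sigma)=\inf_x\max_{s\in\Sigma}d(x,\sigma(s)x).$$
A word of length $n$ has translation length at most $nM(\sigma)$.

Let $\pi'$ be the kernel of $\pi\to H_1(S;\Z/2)$, with generators $h_1,\dots,h_r$. Let $\mathcal W$ be the set of products $h_{i_1}\cdots h_{i_k}$ with $k\ge0$ and $i_1<\dots<i_k$. The trilinear form $\tau(a,b,c)=\tr(a(bc-cb))$ on $2\times2$ matrices is nonzero, and it vanishes on upper triangular matrices. For a representation $\sigma$ put
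$$D(\sigma)=-\log\max_{a,b,c\in\mathcal W}|\tau(\sigma(a),\sigma(b),\sigma(c))|\ \in\ (-\infty,\infty].$$

\begin{lemma}\label{defect}
There is $C$ such that, for every representation $\sigma$:
\begin{itemize}
\item[(i)] If $a,b,c\in\pi'$ have word length at most $n$, where $n\geq1$, then
$$\log|\tau(\sigma(a),\sigma(b),\sigma(c))|\le Cn(1+M(\sigma))-D(\sigma).$$
\item[(ii)] For $\psi\in\Mod$,
$$D(\sigma\psi)\le D(\sigma)+Ce^{2d(Y,\psi Y)}(1+M(\sigma\psi)).$$
\item[(iii)] $D(\sigma)=\infty$ if and only if $\sigma(\pi')$ is reducible.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Lift the $\sigma(h_i)$ to $\SL(2,\C)$. There we have $h^{-1}=\tr h-h$, $h^2=(\tr h)h-1$, and
$$hk+kh=(\tr h)k+(\tr k)h+\tr hk-\tr h\tr k.$$
These identities express each $\sigma(h_i^{\pm1}w)$, $w\in\mathcal W$, as a linear combination of $\sigma(\mathcal W)$. The coefficients are fixed polynomials in finitely many traces, so they are bounded by $e^{C(1+M(\sigma))}$. By induction, a word of length $n$ is such a combination with coefficients bounded by $e^{Cn(1+M(\sigma))}$. Now use trilinearity.

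(ii) By Wolpert's inequality and \cite{Th}, the class $\psi^{-1}$ contains an $e^{2d(Y,\psi Y)}$-Lipschitz map of $Y$. Choose a lift moving a base point of $\h^2$ by at most the diameter of $Y$. The corresponding automorphism sends $\mathcal W$ to elements of $\pi'$ of length at most $Ce^{2d(Y,\psi Y)}$. Apply (i) to $\sigma\psi$ and these elements.

(iii) This follows from (i), since an irreducible group spans all matrices.
\end{proof}

\begin{definition}
For $A\ge1$, a representation $\sigma$ is \underline{$A$-regular} if $M(\sigma)\ge1/A$ and $D(\sigma)\le A(1+M(\sigma))$.
\end{definition}

\subsection{Limits of representations}\label{s:lim}(Compare \cite{CM,Pa}.)
Let $\sigma_n$ be representations whose sizes $M_n=M(\sigma_n)$ are bounded away from zero. Conjugate them so that $\sigma_n(\Sigma)$ moves a fixed point $o\in\h^3$ by at most $2M_n$. All limits are taken along a nonprincipal ultrafilter, and ``most $n$'' refers to this ultrafilter.

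The spaces $(\h^3,d/M_n,o)$ converge to a rescaled $\h^3$ if $\lim M_n<\infty$, and to an $\R$-tree otherwise. The limit action $\sigma_\infty$ has translation lengths $\lim\ell_{\sigma_n}/M_n$. Directly from the definition of size,
\begin{equation}\label{usc}
\lim M(\sigma_n\psi)/M_n\le M(\sigma_\infty\psi)\qquad(\psi\in\Mod).
\end{equation}
In particular $M(\sigma_\infty)\ge1$, so $\sigma_\infty$ has no global fixed point.

Call a complex sequence $(z_n)$ \emph{moderate} if, for some $C$, we have $|z_n|\le e^{CM_n}$ for most $n$. Call it \emph{negligible} if, for each $C$, we have $|z_n|\le e^{-CM_n}$ for most $n$. Moderate sequences modulo negligible ones form an algebraically closed field $\K$ of characteristic zero. The $\sigma_n$ define $\sigma_\K\colon\pi\to\PSL(2,\K)$, which lifts to $\SL(2,\K)$ if $g=2$.

\begin{lemma}\label{limits}
\begin{itemize}
\item[(i)] If all $\sigma_n$ are $A$-regular, then $\sigma_\K(\pi)$ preserves no point and no pair of points of $\mathbb P^1(\K)$. Moreover $\lim\ell_{\sigma_n}(\gamma)/M_n>0$ for some nonseparating loop $\gamma$.
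\item[(ii)] If $D(\sigma_n)/(1+M_n)\to\infty$,  there is an isometric action $\alpha$ of $\pi$ on $\R$ with $\lim M(\sigma_n\psi)/M_n=M(\alpha\psi)$ for all $\psi\in\Mod$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The form $\tau$ does not vanish on $\sigma_\K(\pi')$, so this group is irreducible. This gives the first assertion.

If $\lim M_n<\infty$, then $\K=\C$ and $\sigma_\infty=\sigma_\K$. This representation also fixes no point of $\h^3$, so it is nonelementary. By \cite[\S3]{GKM}, every nonelementary representation is loxodromic on two loops crossing once. Let $\gamma$ be one of them.

Suppose instead that the limit is a tree. If some generator is hyperbolic, take it for $\gamma$. Otherwise two generators $s,s'$ have disjoint fixed subtrees, by Helly's property. Then both $ss'$ and $ss'^{-1}$ are hyperbolic, and one of them represents a nonseparating loop.

(ii) For $b,c\in\pi'$, Lemma \ref{defect} (i) gives
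$$\tr\sigma_n(b^{-1}c^{-1}bc)-2=\tau(\sigma_n(cb)^{-1},\sigma_n(b),\sigma_n(c))\to0.$$
If the limit space is $\h^3$, then $\sigma_\infty(\pi')$ is reducible. If it is a tree, then all commutators of elements of $\pi'$ are elliptic. In both cases $\sigma_\infty$ fixes a point at infinity or preserves a line (see \cite{CM} for trees).

Let $\alpha$ be the action on $\R$ given by the Busemann function or by the line. It has the same translation lengths as $\sigma_\infty$. Also $M(\sigma_\infty\psi)\le M(\alpha\psi)$, as one sees by taking base points on the line or tending to the fixed point. Every action on $\R$ satisfies $M=\frac12\max_{s,s'\in\Sigma}\ell(ss')$, and every action on $\h^3$ satisfies the inequality $\ge$. Hence $M(\alpha\psi)\le\lim M(\sigma_n\psi)/M_n$. Combine this with \eqref{usc}.
\end{proof}

\section{Quasigeodesics on spiraling traintracks}\label{s:track}

Let $\gamma$ be a nonseparating loop. We regard $S'=S\setminus\gamma$ as a surface with two punctures $p^+,p^-$. \emph{Arcs} on $S'$ are simple and end at the punctures. An ideal triangulation $\Delta$ of $S'$ is \emph{balanced} if it contains an arc from $p^+$ to itself and an arc from $p^-$ to itself.

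Fix a component $\tilde S'\subset\h^2$ of the preimage of $S'$. Its boundary lines are the \emph{vertices} of $\tilde S'$, and we give them the boundary orientation. Let $\sigma\colon\pi\to\PSL(2,\K)$, where $\K$ is an algebraically closed field of characteristic zero. Suppose that
$$\sigma(\gamma)=PUP^{-1},\qquad U=\operatorname{diag}(\lambda,\lambda^{-1}),\qquad\lambda^4\ne1,\qquad\det P=1.$$
Let $\tilde\gamma$ be the axis of $\gamma$, and let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For $h\in\pi$, call $\sigma(h)P$ a \emph{frame} of the oriented line $h\tilde\gamma$, and $\sigma(h)PJ$ a frame of its reverse. Moving one period forward along an oriented line multiplies a frame on the right by $U$.

\begin{definition}
The \underline{color} of a vertex is the image of $\infty\in\mathbb P^1(\K)$ under any of its frames. An arc is \underline{good} if the two ends of a lift have different colors. A system of arcs is good if all its arcs are.
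\end{definition}

Over $\C$, with $|\lambda|>1$, the color is the attracting fixed point of the holonomy along the vertex.

Given a balanced $\Delta$, form a traintrack by attaching its $6g-6$ arcs to $\gamma$. We attach them so that a train arriving from either side continues along $\gamma$ in the boundary orientation of that side. The complementary regions are trigons.

A weight system consists of weights on the arcs, with equal totals on the two sides of $\gamma$, together with a twisting weight along $\gamma$. Since $\Delta$ is balanced, there are positive weight systems. They have $6g-6$ free parameters and form an open subset of $\ML$ (see \cite{PH}).

For each oriented arc $e$ of $\Delta$, choose a lift. Orient the lines at its two ends in the direction of a train traversing $e$, and choose a frame of each, with the elements $h$ independent of $\sigma$. Put
$$B_e=(\text{initial frame})^{-1}(\text{terminal frame}),$$
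and let $b_e$ be the upper left entry of $B_e$. The initial line is oriented against its boundary orientation. So its color is the image of $0$ under the initial frame, and
\begin{equation}\label{good}
e\text{ is good}\iff B_e(\infty)\ne0\iff b_e\ne0.
\end{equation}

The frames along the lifted train path of a leaf are the partial products of a biinfinite word
\begin{equation}\label{word}
\cdots U^{n_j}B_{e_j}U^{n_{j+1}}B_{e_{j+1}}\cdots.
\end{equation}
Up to a bounded error, each $n_j$ is the ratio of the twisting weight to the weight crossing $\gamma$. So for each $N\geq1$ we can fix a nonempty open set $V(\gamma,\Delta,N)\subset\ML$ on which all $n_j\ge N$.

The following plays the role of the small angle estimate \cite[Proposition 4.1]{Ba}.

\begin{proposition}\label{pingpong}
Let $\K=\C$ and $R\ge2$. Suppose that $|\lambda|^N\ge4R^2$ and that, for every $e$, the entries of $B_e$ have modulus at most $R$ and $|b_e|\ge1/R$. Then $V(\gamma,\Delta,N)\subset\Omega_\sigma$.
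\end{proposition}

\begin{proof}
Let $\mathcal C=\{z\in\C^2:|z_2|\le|z_1|/(2R^2)\}$. For $z\in\mathcal C$ we have
$$|(B_ez)_1|\ge|z_1|/(2R),\qquad|(B_ez)_2|\le2R|z_1|.$$
Hence for $n\ge N$ the matrix $U^nB_e$ preserves $\mathcal C$ and multiplies $|z_1|$ by at least $|\lambda|^{n/2}$. Apply a subword of \eqref{word} to the vector $(1,0)$. If the subword has $k$ letters $U$, it follows that its norm is at least $|\lambda|^{k/2}/(2R)$.

The corresponding part of the train path has length at most $C(k+1)$. Its image under an equivariant map $f$ stays at bounded distance from the images of $o$ under the frames. So $f$ sends these train paths to uniform quasigeodesics. Since $f$ is Lipschitz, the paths are uniform quasigeodesics in $\h^2$ as well. They therefore lie uniformly close to the geodesic leaves, and the assertion follows.
\end{proof}

\section{Existence of good triangulations}\label{s:tri}

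Triangulations whose arcs have distinctly colored ends were constructed by Allegretti and Bridgeland \cite{AB}. Here the colors are prescribed, and the triangulation has to be balanced.

\begin{proposition}\label{triangulation}
In the setting of \S\ref{s:track}, suppose that $\sigma(\pi)$ preserves no point and no pair of points of $\mathbb P^1(\K)$. If $g=2$, suppose that $\sigma$ lifts to $\SL(2,\K)$. Then $S'$ has a good balanced triangulation.
\end{proposition}

Cut $S'$ along disjoint good arcs, and let $W$ be one of the pieces. Call $W$ \emph{rich} if the vertices of its universal cover have at least three colors.

\begin{lemma}\label{cut}
\begin{itemize}
\item[(i)] If a rich piece is cut further along good arcs, then some resulting piece is rich.
\item[(ii)] Suppose that $\partial W\ne\emptyset$, and that $W$ with its interior punctures filled is not a disk. Then $W$ contains a good nonseparating arc with both ends on $\partial W$.
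\item[(iii)] A rich piece without interior punctures has a good triangulation.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Two-colored lifts of pieces that share a good arc have the same two colors.

(ii) Take any nonseparating arc with ends on $\partial W$. If it is not good, slide an outermost end across the adjacent boundary arc. This changes the color of that end.

(iii) By (i) and (ii), we may assume that $W$ is a polygon. If some color occurs only once, draw all diagonals from that vertex. Otherwise choose three consecutive vertices with different colors, which exist because $W$ is rich. Cutting off their triangle leaves a rich polygon, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{triangulation}]
{\it Step 1.} We show that $\Gamma=\sigma(\pi_1(S'))$ preserves no point and no pair. In particular $S'$ is rich.

The group $\sigma(\pi)$ is generated by $\Gamma$ and an element $t$ with $t\gamma_1t^{-1}=\gamma_2$. Here $\gamma_1,\gamma_2\in\Gamma$ are the images of the two peripheral loops, oriented so as to be homologous in $S'$.

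If $\Gamma$ fixes $z$, then $\gamma_1$ and $\gamma_2$ have the same derivative at $z$. The derivatives of $\gamma_2$ at its two fixed points are different, so $tz=z$. If $\Gamma$ preserves a pair, then this pair is the fixed set of both $\gamma_1$ and $\gamma_2$, so $t$ preserves it. Both conclusions are excluded.

{\it Step 2.} A \emph{cut system} at one puncture is a set of $2g-2$ disjoint arcs from that puncture to itself, whose complement is a disk containing the other puncture. Its arcs and the peripheral loop generate $\pi_1(S')$. Since $\Gamma$ fixes no color, every cut system contains a good arc.

Starting from such an arc and applying Lemma \ref{cut} (ii) repeatedly, we obtain a good cut system $a_1,\dots,a_{2g-2}$ at $p^+$. Its dual is a cut system at $p^-$. So, after renumbering, there is a good arc $b$ from $p^-$ to itself that crosses $a_1$ once and misses the other $a_j$.

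If $g\ge3$, choose $j\ne1$ so that $a_j$ and $b$ have different classes mod $2$ on the filled surface. Then $a_j\cup b$ does not separate, and Lemma \ref{cut} (i), (iii) finish the proof.

{\it Step 3.} Let $g=2$. The arcs $a=a_2$ and $b$ cut $S'$ into annuli $W_1,W_2$, with one vertex on each boundary component. If both are rich, apply Lemma \ref{cut} (iii). Otherwise we may assume that $W_2$ is rich, and that a lift $\tilde W_1$ has exactly two colors $y,y'$.

Give $W_2$ a good triangulation and $W_1$ any triangulation. The colors alternate along each side of $\tilde W_1$. Hence exactly one arc $\eta$ of the resulting triangulation of $S'$ fails to be good. Choose a lift $\tilde\eta\subset\tilde W_1$ with both ends colored $y$.

This triangulation of the twice-punctured torus has a half-turn symmetry that reverses $\eta$ and exchanges $a$ and $b$. It extends to the hyperelliptic involution of $S$. Let $\iota$ be its lift reversing $\tilde\eta$.

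The hyperelliptic involution acts trivially on $\SL(2)$-characters (see \cite{HL}), and $\sigma$ is irreducible. So some $I\in\PSL(2,\K)$ conjugates a lift $\hat\sigma$ of $\sigma$ to $\hat\sigma\circ\iota_*$. We have $I\ne1$: the automorphism $\iota_*$ inverts a set of generators of $\pi$, and only $\pm1\in\SL(2,\K)$ are their own inverses.

The map $\iota$ acts on colors by $I$. Thus $I$ fixes $y$ and preserves $\{y,y'\}$, so it has no fixed points other than $y$ and $y'$.

Now flip $a$ and $b$. Each new arc joins a color in $\{y,y'\}$ to a color outside this set, so it is good. One joins $p^-$ to itself and the other joins $p^+$ to itself. In the new triangulation, the two vertices opposite $\tilde\eta$ are exchanged by $\iota$. Their colors are $u$ and $Iu$ with $u\notin\{y,y'\}$, so they are different. Flipping $\eta$ gives a good balanced triangulation.
\end{proof}

\begin{theorem}\label{uniform}
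For every $A$ there are nonempty open sets $V_1,\dots,V_k\subset\ML$ such that, for each $A$-regular representation $\sigma$, some $V_i$ is contained in $\Omega_\sigma$.
\end{theorem}

\begin{proof}
Enumerate the countably many sets $V(\gamma,\Delta,N)$. If the theorem fails, there are $A$-regular $\sigma_n$ such that $\Omega_{\sigma_n}$ contains none of the first $n$ sets.

Take $\sigma_\K$ and $\gamma$ as in Lemma \ref{limits} (i). For some $c>0$ and most $n$, the larger eigenvalue of $\sigma_n(\gamma)$ satisfies $|\lambda_n|\ge e^{cM_n}$. The spectral projections of $\sigma_n(\gamma)$ are therefore moderate, and their columns provide a moderate sequence of diagonalizing matrices $P_n\in\SL(2,\C)$.

Let $\Delta$ be given by Proposition \ref{triangulation} for $\sigma_\K$. The matrices $B_e$ of the $\sigma_n$ are moderate, and by \eqref{good} the entries $b_e$ are not negligible. Hence for some $C$ and most $n$, the bounds of Proposition \ref{pingpong} hold with $R=2e^{CM_n}$.

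Since $M_n\ge1/A$, a single $N$ satisfies $|\lambda_n|^N\ge4R^2$ for most $n$. Then $V(\gamma,\Delta,N)\subset\Omega_{\sigma_n}$ for infinitely many $n$, a contradiction.
\end{proof}

\section{Energy along Teichm\"uller rays}\label{s:energy}

For $X\in\TT$ and a representation $\sigma$, let $E(X,\sigma)$ be the infimum of $\int_X|f_z|^2\,dx\,dy$ over $\sigma$-equivariant maps $f\colon\tilde X\to\h^3$. Then
\begin{equation}\label{qc}
E(\psi X,\sigma)=E(X,\sigma\psi),\qquad E(X',\sigma)\le e^{2d(X,X')}E(X,\sigma).
\end{equation}
Moreover there is $C$, independent of $\sigma$, with
\begin{equation}\label{EM}
M(\sigma)^2/C\le E(Y,\sigma)\le CM(\sigma)^2.
\end{equation}
For the upper bound, take a triangulation of $S$ with one vertex. Send that vertex to a point of almost minimal displacement, and extend by geodesic coning.

For the lower bound, embed each $s\in\Sigma$ in a one-parameter group $s^t$ of isometries of $\h^2$. For $z$ in a fixed disk,
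$$d(f(z),\sigma(s)f(z))^2\le C\int_0^1|df|^2(s^tz)\,dt.$$
Now sum over $s$ and integrate over the disk.

\subsection{Superharmonicity}
Let $\rho$ be nonelementary, and write $E=E(\cdot,\rho)$. The next result is a refinement, due to Kim, Wan and Zhang \cite{KWZ}, of a theorem of Toledo \cite{To}. We include the computation for equivariant maps.

\begin{proposition}\label{super}
The function $1/E$ is superharmonic on every holomorphic disk in $\TT$.
\end{proposition}

\begin{proof}
The infimum is attained by a unique harmonic map, which depends smoothly on $X$ \cite{Co,EL}. It suffices to compute the Levi form along the disk given by $\zeta\nu$, where $\nu$ is a smooth Beltrami differential and $\zeta\in\C$ is small.

Let $\langle\,,\rangle$ be the complex bilinear extension of the metric of $\h^3$, and put $a=f_z$. The energy of $f$ at the parameter $\zeta$ is
$$\int\frac{|\bar a-\zeta\nu a|^2}{1-|\zeta\nu|^2}
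=\int|a|^2-2\operatorname{Re}\Big(\zeta\int\nu\langle a,a\rangle\Big)+2|\zeta|^2\int|\nu a|^2+O(|\zeta|^3).$$
Substitute the harmonic maps $f^\zeta=\exp_f(\zeta w+\bar\zeta\bar w+O(|\zeta|^2))$. The coefficient of $|\zeta|^2$ in the first term is
$$\int|\nabla_zw|^2+|\nabla_{\bar z}w|^2+|w\wedge a|^2+|w\wedge\bar a|^2.$$
Integration by parts in curvature $-1$ gives
$$\int|\nabla_zw|^2-|\nabla_{\bar z}w|^2=\int|w\wedge a|^2-|w\wedge\bar a|^2,$$
so this coefficient is at least $2\int|\nabla_{\bar z}w|^2$. The second term contributes $-4\operatorname{Re}\int\langle\nu a,\overline{\nabla_{\bar z}w}\rangle$. Therefore, at $\zeta=0$,
$$E_{\zeta\bar\zeta}\ge2\int|\nabla_{\bar z}w-\nu a|^2.$$
Since $\nabla_{\bar z}a=0$, we also have
$$E_\zeta=-\int\nu\langle a,a\rangle=\int\langle\nabla_{\bar z}w-\nu a,a\rangle.$$
The Cauchy--Schwarz inequality now gives $2|E_\zeta|^2\le E\,E_{\zeta\bar\zeta}$, that is, $(1/E)_{\zeta\bar\zeta}\le0$.
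\end{proof}

Put $E_t=E(X_t(q),\rho)$ and $v_t=\log E_t$. By \eqref{qc}, $|\dot v_t|\le2$. We integrate over Teichm\"uller disks, as Forni \cite{Fo} does for the Hodge norm.

\begin{corollary}\label{drift}
Let $B\subset\QQ^1$ be compact and rotation invariant, and let $Z\subset B$ be measurable.
\begin{itemize}
\item[(i)] There is $C$ with $m\{q\in B:E_t<\epsilon\}\le C\epsilon$ for all $t,\epsilon>0$.
\item[(ii)] $\displaystyle\liminf_{T\to\infty}\frac1T\int_Z\Big(v_T-v_0-\frac12\int_0^T\dot v_t^2\,dt\Big)dm\ge0$.
\end{itemize}
\end{corollary}

\begin{proof}
The points $X_t(e^{i\theta}q)$ form a holomorphic disk, on which $(r,\theta)=(2t,\theta)$ are hyperbolic polar coordinates. Superharmonicity gives $\int_BE_t^{-1}dm\le\int_BE_0^{-1}dm$, and (i) follows.

On the same disk, superharmonicity of $e^{-v}$ gives
$$v_{rr}+v_r\coth r+\frac{v_{\theta\theta}}{\sinh^2r}\ge v_r^2.$$
Multiply by a smooth function $\phi(\theta)\ge0$, and integrate $dr\,d\theta$ over $1\le r\le2T$. Since $|v_r|\le1$, the first term contributes $O(1)$. So does the third, after moving both derivatives onto $\phi$. Thus
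$$\int\phi(\theta)\Big(v_T-v_0-\frac12\int_0^T\dot v_t^2\,dt\Big)d\theta\ge-C_\phi.$$

The expression in parentheses has modulus at most $4T$. Therefore, after dividing by $T$, the lower limit stays nonnegative when $\phi$ is replaced by an $L^1$-limit of such functions. This includes the indicator function of $\{\theta:e^{i\theta}q\in Z\}$. Integrate over $q\in B$ and apply Fatou's lemma.
\end{proof}

\subsection{Oscillation near elementary representations}

\begin{lemma}\label{segment}
For every $H>0$ there are $L>0$, a finite set $\Psi\subset\Mod$ containing $1$, and a nonempty relatively compact open set $O\subset\QQ^1$ such that:
\begin{itemize}
\item[(i)] every isometric action $\alpha$ on $\R$ with $M(\alpha)=1$ satisfies $M(\alpha\psi)>H$ for some $\psi\in\Psi$;
\item[(ii)] for $q\in O$ and $\psi\in\Psi$, the segment $\{X_t(q):0\le t\le L\}$ passes within distance $1$ of $\psi Y$.
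\end{itemize}
\end{lemma}

\begin{proof}
Fix an orientation character $\chi\colon\pi\to\{\pm1\}$. Actions with this character, up to conjugation by translations, form the vector space $H^1(\pi;\R_\chi)$. The size $M$ is a norm on it.

Let $\alpha$ be a unit vector. There is a one-holed torus in $S$ on whose complement $W$ the character $\chi$ is trivial and $\alpha$ is nontrivial. This is clear if $\chi$ is trivial. Otherwise choose any such $W$ on which $\chi$ is trivial. If $\alpha$ were trivial on $W$, its image would be an abelian group containing a reflection, and would fix a point.

So there are loops $c,c'\subset W$ crossing once, with $\alpha(c)$ a nontrivial translation. Powers of the Dehn twist about $c$ make $M$ arbitrarily large. By compactness, a finite set $\Psi_\chi\subset\Mod$ satisfies (i) for the character $\chi$.

Let $N_\chi\subset\Mod$ be the group fixing every conjugacy class of actions with character $\chi$. It is normal in the stabilizer of $\chi$, which has finite index. It is infinite, since it contains the twist about $\partial W$. Hence the fixed points of its pseudo-Anosov elements are dense in $\PML$ \cite{MP}.

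It follows that $N_\chi$ is topologically transitive on $\PML\times\PML$. Indeed, let $U_1^+\times U_1^-$ and $U_2^+\times U_2^-$ be nonempty open sets. Choose independent pseudo-Anosov elements $k_1,k_2\in N_\chi$, with the attracting point of $k_1$ in $U_1^+$ and the repelling point of $k_2$ in $U_2^-$. For large $n$, the element $k_1^nk_2^n$ takes a point of $U_2^+\times U_2^-$ into $U_1^+\times U_1^-$.

For $\psi\in\Mod$, let $\mathcal U_\psi\subset\PML\times\PML$ consist of the filling pairs whose geodesic passes at distance less than $1$ from $\psi Y$. This set is open and nonempty, and $k\,\mathcal U_\psi=\mathcal U_{k\psi}$.

By transitivity we can choose, successively for each $\chi$ and each $\psi\in\Psi_\chi$, an element $k\in N_\chi$ so that $\mathcal U_1$ and all the sets $\mathcal U_{k\psi}$ have a common point. Let $\Psi$ consist of $1$ and these products $k\psi$. It satisfies (i), because $\alpha k\psi$ is conjugate to $\alpha\psi$ when $\alpha$ has character $\chi$. On the geodesic of the common point, take a differential preceding all the encounters, and let $O$ be a small neighborhood of it.
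\end{proof}

\begin{proposition}\label{osc}
There are $L>0$ and a nonempty relatively compact open set $O\subset\QQ^1$ with the following property. For every $\epsilon>0$ there is $A$ such that, if $q\in O$, $M(\sigma)\ge\epsilon$, and $\sigma$ is not $A$-regular, then $\log E(X_t(q),\sigma)$ oscillates by at least $1$ on $[0,L]$.
\end{proposition}

\begin{proof}
By \eqref{qc} and \eqref{EM}, there is $C_0$ such that
$$|\log E(X,\sigma)-2\log M(\sigma\psi)|\le C_0\qquad\text{whenever }d(X,\psi Y)\le1.$$
Apply Lemma \ref{segment} with $\log H=C_0+1$.

Suppose that the assertion fails for some $\epsilon$. We obtain counterexamples $(q_n,\sigma_n)$ with $M_n\ge\epsilon$ and $D(\sigma_n)/(1+M_n)\to\infty$. By Lemma \ref{limits} (ii) and Lemma \ref{segment} (i), some $\psi\in\Psi$ satisfies $M(\sigma_n\psi)>HM_n$ for most $n$. The segment of $q_n$ passes within distance $1$ of both $Y$ and $\psi Y$. So the oscillation is at least $2\log H-2C_0=2$, a contradiction.
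\end{proof}

\section{The measure of the realizable laminations}\label{s:main}

\subsection{Magnifying a closed cone}

\begin{lemma}\label{porous}
Let $\NN\subset\ML$ be a closed cone containing $0$, let $V\subset\ML$ be open and nonempty, and let $B,K\subset\QQ^1$ be compact. Let $Z_t$ consist of the $q=(F,G)\in B$ with $F\in\NN$ such that, for some $\psi\in\Mod$,
$$g_tq\in\psi K\qquad\text{and}\qquad\psi V\cap\NN=\emptyset.$$
Then $m(Z_t)\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
By inner regularity we may assume that $F$ is generic for every $(F,G)\in B$. Let $B^-\subset\ML$ be the compact set of second coordinates of $B^\sharp$.

A generic lamination fills with every nonzero lamination not proportional to it. So we can cover $K^\sharp$ by finitely many compact products $K^+\times K^-$, each accompanied by a compact set $V'\subset V$ of positive measure with $V'\times K^-\subset\QQ$. Fix one such product. It suffices to bound the measure of the part $Z'$ of $Z_t^\sharp$ for which $\psi^{-1}g_tq\in K^+\times K^-$, with $\psi$ as in the statement.

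Let $G_\psi\subset B^-\cap e^t\psi K^-$ be the set of second coordinates of the points of $Z'$ corresponding to a given $\psi$. By invariance and homogeneity of $\mu$,
$$(\mu\times\mu)(Z')\le\sum_\psi\mu(e^{-t}\psi K^+)\mu(G_\psi)
=\frac{\mu(K^+)}{\mu(V')}\sum_\psi(\mu\times\mu)(e^{-t}\psi V'\times G_\psi).$$
The last sets lie in $g_{-t}\psi(V'\times K^-)$. Since $\Mod$ acts properly on $\QQ$, their overlap is bounded independently of $t$. Therefore
$$(\mu\times\mu)(Z')\le C\mu(B^-)\mu(I_t),\qquad\text{where }I_t=\bigcup_{G_\psi\ne\emptyset}e^{-t}\psi V'.$$

The set $I_t$ is disjoint from $\NN$. If $F'\in I_t$, there is $q=(F,G)\in B$ with $F\in\NN$ and $\Ext_{X_t(q)}(F')\le Ce^{-2t}$. By \eqref{ext}, $F'$ lies in a fixed compact subset of $\ML$, and $i(F,F')\le Ce^{-2t}$.

Here $F$ ranges over a compact set of generic elements of $\NN$. Hence every limit of points of $I_t$, as $t\to\infty$, is a multiple of such an element and lies in $\NN$. Thus the sets $I_t$ are uniformly bounded, and each point of $\ML$ lies outside $I_t$ for all large $t$. By dominated convergence, $\mu(I_t)\to0$.
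\end{proof}

\subsection{Full measure}

\begin{theorem}\label{main}
Every nonelementary representation $\rho$ satisfies $\mu(\ML\setminus\Omega_\rho)=0$.
\end{theorem}

\begin{proof}
Suppose that the closed cone $\NN=\ML\setminus\Omega_\rho$ has positive measure. Let $B\subset\QQ^1$ consist of the differentials over the closed unit ball about $Y$. Every ray of $\ML$ is represented by the first coordinate of an interior point of $B$. So $Z=\{(F,G)\in B:F\in\NN\}$ has positive measure.

Let $\mathbf P$ be the normalized restriction of $m$ to $Z$. The \emph{frequency} of a family of events $Z_t\subset Z$ is $\liminf_{T\to\infty}\frac1T\int_0^T\mathbf P(Z_t)\,dt$.

The inclusion $V\subset\Omega_{\rho\psi}$ is equivalent to $\psi V\cap\NN=\emptyset$. Hence Theorem \ref{uniform} and Lemma \ref{porous} show that, for every $A$ and every compact $K\subset\QQ^1$,
\begin{equation}\label{rare}
\mathbf P\{g_tq\in\psi K\text{ for some $\psi$ with $\rho\psi$ $A$-regular}\}\longrightarrow0
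\end{equation}
as $t\to\infty$.

{\it Step 1. The energy grows exponentially.}
Take $O$ and $L$ from Proposition \ref{osc}. By ergodicity, the event $g_tq\in\Mod\cdot O$ has frequency $p>0$. By Corollary \ref{drift} (i), there is $\epsilon>0$ with $\mathbf P(E_t<\epsilon)<p/2$ for all $t$.

If $g_tq\in\psi O$ and $E_t\ge\epsilon$, then $M(\rho\psi)$ has a positive lower bound, by \eqref{qc} and \eqref{EM}. By Proposition \ref{osc} and \eqref{rare}, the event that $v$ oscillates by at least $1$ on $[t,t+L]$ therefore has frequency at least $p/2$.

On this event $\int_t^{t+L}\dot v^2\ge1/L$. So Corollary \ref{drift} (ii) gives
\begin{equation}\label{growth}
\liminf_{T\to\infty}\frac1T\int(v_T-v_0)\,d\mathbf P\ \ge\ 2\kappa,\qquad\text{where }\kappa=\frac p{8L^2}.
\end{equation}

{\it Step 2. Choice of times.}
Call $t$ a \emph{record time} for $q$ if
\begin{equation}\label{record}
E_{t-s}\le e^{-\kappa s}E_t\qquad(0\le s\le t).
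\end{equation}
We use the argument of Pliss's lemma. The function $t\mapsto\max_{0\le s\le t}(v_s-\kappa s)$ is $2$-Lipschitz, and it is locally constant off the set of record times. So the record times in $[0,T]$ have measure at least $(v_T-v_0-\kappa T)/2$. By \eqref{growth}, their frequency is at least $\kappa/2$.

Let $\delta(q)$ be the distance from $X_0(q)$ to the orbit $\Mod\cdot Y$. Birkhoff's theorem, applied to the bounded function $\delta\circ g_{-1}-\delta$, shows that $\delta(g_{-s}q)/s$ converges almost everywhere as $s\to\infty$. By recurrence the limit is zero. Hence, with $\eta=\kappa/20$, the $\Mod$-invariant function
$$\Phi(q)=\sup_{s\ge0}\big(\delta(g_{-s}q)-\eta s\big)$$
is finite almost everywhere. By ergodicity we can choose $\Phi_0\ge2$ so large that the event
\begin{equation}\label{event}
t\ge1\text{ is a record time for }q,\quad\text{and}\quad\Phi(g_tq)\le\Phi_0
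\end{equation}
has frequency at least $\kappa/4$.

{\it Step 3. Regularity at these times.}
Assume \eqref{event}. The constants below do not depend on $q$ or $t$. Let $n=\lfloor t\rfloor$. For $0\le j\le n$ choose $\psi_j\in\Mod$ with
$$d(X_{t-j},\psi_jY)\le\Phi_0+\eta j.$$
Since $d(X_{t-n},Y)\le2$, we may take $\psi_n=1$. Then
$$d(\psi_jY,\psi_{j+1}Y)\le2\eta j+C.$$

By \eqref{qc}, \eqref{EM} and \eqref{record},
$$M(\rho\psi_j)\le Ce^{\eta j}\sqrt{E_{t-j}}\le Ce^{(\eta-\kappa/2)j}\sqrt{E_t}.$$
As $E_0$ is bounded below on $B$, \eqref{record} with $s=t$ also gives $1\le Ce^{-\kappa j/2}\sqrt{E_t}$ for all $j\le n$.

Since $\rho$ is nonelementary, $D(\rho)<\infty$ by Lemma \ref{defect} (iii). Apply Lemma \ref{defect} (ii) to each of the steps from $\rho\psi_{j+1}$ to $\rho\psi_j$. We obtain
$$D(\rho\psi_0)\le D(\rho)+C\sqrt{E_t}\sum_{j\ge0}e^{(5\eta-\kappa/2)j}\le C\sqrt{E_t},$$
because $5\eta<\kappa/2$.

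Finally, $d(X_t,\psi_0Y)\le\Phi_0$ gives
$$1/C\le\sqrt{E_t}\le CM(\rho\psi_0).$$
Thus $\rho\psi_0$ is $A$-regular for a fixed $A$. Also $g_tq\in\psi_0K$, where $K$ is the compact set of differentials over the closed ball of radius $\Phi_0$ about $Y$. Since \eqref{event} has positive frequency, this contradicts \eqref{rare}.
\end{proof}

\subsection{Proof of Theorem B}\label{s:app}
If a loop $\gamma$ is realized with constant $c$, then $\ell_\rho(\gamma)\ge\ell_Y(\gamma)/c$. This and Theorem \ref{main} give (i).

For (ii), choose a relatively compact open subset of the projectivization of $\Omega_\rho$ that carries a proportion greater than $1-\epsilon$ of the measure of $\{\ell_Y\le1\}$. One constant of realization works on this subset. By Mirzakhani's theorem \cite{Mi}, the rescaled counting measures of simple loops converge to a positive multiple of $\mu$. This proves (ii).

For (iii), let $\mathcal G$ be the group in question. We use the construction of McCarthy and Papadopoulos \cite{MP}. Let $\Lambda\subset\PML$ be the set of accumulation points of $\mathcal G\cdot Y$ in Thurston's compactification. Let $\Lambda'$ be the closed set of $[F]$ such that $i(F,F')=0$ for some $[F']\in\Lambda$.

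We first show that $\Lambda'$ is null. Suppose that $F$ is generic and $[F]\in\Lambda'$. Then $[F]\in\Lambda$, so $\psi_nY\to[F]$ for some $\psi_n\in\mathcal G$. For a fixed loop $\gamma$, the loops $\psi_n\gamma$ have constant length on $\psi_nY$. Their projective limits therefore have zero intersection with $F$, and so equal $[F]$. Hence $\ell_Y(\psi_n\gamma)\to\infty$, whereas $\ell_\rho(\psi_n\gamma)$ is constant. So $F\notin\Omega_\rho$, and Theorem \ref{main} shows that $\Lambda'$ is null.

Suppose now that the action on $\PML\setminus\Lambda'$ is not properly discontinuous. Then there are distinct $\psi_n\in\mathcal G$, and $F_n\to F\neq0$ in $\ML$, such that $[F_n]$ and $[\psi_nF_n]$ stay in a compact subset of $\PML\setminus\Lambda'$. After passing to a subsequence, and exchanging $\psi_n$ with $\psi_n^{-1}$ if necessary, we may assume that $\ell_Y(\psi_nF_n)\le\ell_Y(F_n)$.

We may also assume that $\psi_n^{-1}Y\to[F']\in\Lambda$. This means that $\ell_Y(\psi_n\,\cdot)/s_n\to i(F',\cdot)$ locally uniformly, for some $s_n\to\infty$. Therefore $i(F',F)=0$, contrary to $[F]\notin\Lambda'$. \qed

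\begin{thebibliography}{99}

\bibitem{AB} D.~Allegretti and T.~Bridgeland, \emph{The monodromy of meromorphic projective structures}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{ABEM} J.~Athreya, A.~Bufetov, A.~Eskin and M.~Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

\bibitem{Ba} S.~Baba, \emph{$2\pi$-grafting and complex projective structures, I}, Geom. Topol. 19 (2015); arXiv:1011.5051.

\bibitem{Bo} B.~Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).

\bibitem{Co} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{CM} M.~Culler and J.~Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).

\bibitem{EL} J.~Eells and L.~Lemaire, \emph{Deformations of metrics and associated harmonic maps}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).

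\bibitem{Fo} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem{GKM} D.~Gallo, M.~Kapovich and A.~Marden, \emph{The monodromy groups of Schwarzian equations on closed Riemann surfaces}, Ann. of Math. 151 (2000).

\bibitem{GM} F.~Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem{GMB} S.~Ghazouani and F.~Martin-Baillon, \emph{Spectrum of $\SL(2,\R)$-characters: the once-punctured torus case}, preprint.

\bibitem{Gor} C.~Gordon, \emph{Problems}, Workshop on Heegaard Splittings, Geom. Topol. Monogr. 12 (2007).

\bibitem{HL} V.~Heu and F.~Loray, \emph{Flat rank two vector bundles on genus two curves}, Mem. Amer. Math. Soc. 259 (2019).

\bibitem{Ke} S.~Kerckhoff, \emph{The measure of the limit set of the handlebody group}, Topology 29 (1990).

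\bibitem{KWZ} I.~Kim, X.~Wan and G.~Zhang, \emph{Plurisuperharmonicity of reciprocal energy function on Teichm\"uller space and Weil--Petersson metric}, J. Math. Pures Appl. 141 (2020).

\bibitem{LF} T.~Le Fils, \emph{Pentagon representations and complex projective structures on closed surfaces}, Pacific J. Math. 310 (2021).

\bibitem{LM} M.~Lustig and Y.~Moriah, \emph{Are large distance Heegaard splittings generic?}, with an appendix by V.~Gadre, J. Reine Angew. Math. 670 (2012).

\bibitem{Ma82} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem{Ma86} H.~Masur, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem{MP} J.~McCarthy and A.~Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem{Mi} M.~Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).

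\bibitem{OS} K.~Ohshika and M.~Sakuma, \emph{Subgroups of mapping class groups related to Heegaard splittings and bridge decompositions}, Geom. Dedicata 180 (2016).

\bibitem{Pa} A.~Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem{PH} R.~Penner and J.~Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Studies 125, 1992.

\bibitem{TWZ} S.~P.~Tan, Y.~L.~Wong and Y.~Zhang, \emph{End invariants for $\SL(2,\C)$ characters of the one-holed torus}, Amer. J. Math. 130 (2008).

\bibitem{Th} W.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem{To} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. 22 (2012).

\bibitem{Ve} W.~Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\end{thebibliography}
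\end{document}
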